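\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\P{\mathbb P}
\def\A{\mathbb A}
\def\O{\mathcal O}
\def\X{\mathcal X}
\def\Mb{\overline M}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}
\title[Deligne--Mumford space and K\"ahler--Einstein metrics]{The Deligne--Mumford Compactification and K\"ahler--Einstein Metrics on Moduli Spaces of Parabolic Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Fano moduli space of rank two parabolic bundles on a line with $n\geq5$ marked points is K\"ahler--Einstein for every position of the points. For odd $n$, when these spaces are smooth, we identify their Gromov--Hausdorff compactification with the Deligne--Mumford space $\Mb_{0,n}/\mathfrak S_n$ and describe every limit. The proof combines conformal blocks and a fixed point theorem for abelian $2$-groups.
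\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

For a projective line $C$ with $n\geq5$ distinct marked points, let $N_C$ be the moduli space of semistable rank two parabolic bundles on $C$ with trivial determinant and weights $\pm\frac14$. It is a Fano variety of dimension $n-3$. If $n=2r+3$ is odd, then $N_C$ is smooth and is the variety of $(r-1)$-planes in a smooth intersection of two quadrics in $\P^{2r+2}$ \cite{Cas}. It is also the Fano model of the blow-up of $\P^{2r}$ at $2r+3$ points \cite{Ba,Mu,AC}. For $n=5$ these are the quartic Del Pezzo surfaces.

We determine which of the $N_C$ are K\"ahler--Einstein and how the metrics degenerate. In Section \ref{degenerations} we attach to every stable $n$-pointed curve $C$ of genus zero an explicit $\Q$-Fano variety $Y_C$, equal to $N_C$ when $C$ is smooth. Write $M^K$ for the K-moduli space of $\Q$-Fano varieties of this dimension and volume.

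\begin{thm}\label{MT}
Let $n\geq5$.
\begin{enumerate}
\item Every $Y_C$ is K-polystable, and so admits a K\"ahler--Einstein metric. The dimension of a maximal torus of $\Aut(Y_C)$ is the number of nodes of $C$. Every $N_C$ is K-stable.
\item The assignment $C\mapsto Y_C$ defines an injective morphism
$$\Phi\colon\Mb_{0,n}/\mathfrak S_n\longrightarrow M^K.$$
\item If $n$ is odd, then $\Phi$ is the normalization of an irreducible component of $M^K$. It induces a homeomorphism from $\Mb_{0,n}/\mathfrak S_n$ onto the Gromov--Hausdorff compactification $M_n^{GH}$ of the space of K\"ahler--Einstein manifolds $N_C$.
\end{enumerate}
\end{thm}

For $n=5$ this is the theorem of Mabuchi--Mukai \cite{MM}, reproved by Odaka--Spotti--Sun \cite{OSS}. The method of \cite{OSS} has since identified K-moduli spaces with GIT quotients in higher dimensions, for example for intersections of two quadrics \cite{SS} and for cubic threefolds \cite{LiuXu}. For odd $n\geq7$ our answer differs from the GIT quotient of binary forms, since its boundary has $(n-3)/2$ irreducible divisors.

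Xu and Zhuang \cite[Problem 9]{XZ} ask whether the moduli space of bundles with fixed determinant on any smooth curve is K-stable, and they ask for a modular description of the K-polystable limits. They record a theorem of Keller, which gives K-stability in rank two and odd degree for a general curve. Theorem \ref{MT} answers both questions for rank two parabolic bundles in genus zero. It makes no claim about curves of positive genus.

We take from \cite{OSS} the idea of comparing the metric compactification with a compact algebraic candidate. We verify K-polystability directly, and an open and closed argument like theirs enters at the end. The steps are as follows.
\begin{enumerate}
\item Conformal blocks give a family of $\Q$-Fano varieties over $\Mb_{0,n}$, whose fibre at $C$ degenerates to $Y_C$.
\item Every $Y_C$ is K-polystable. This gives $\Phi$.
\item $\Phi$ is injective, by a Torelli theorem for the varieties $Y_C$.
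\item The image of $\Phi$ is closed by compactness. For odd $n$, deformation theory shows that it fills out a component of $M^K$.
\end{enumerate}

In \cite{OSS} degenerations are controlled by a volume bound on singularities, and by the Geiser and Bertini involutions, which survive in the limit. We use involutions alone. A group of $2^{n-1}$ elementary transformations survives on every $Y_C$, up to a torus. An equivariant special degeneration of $Y_C$ would be centred on an invariant rationally connected subvariety, and the orbits of the group turn out to be too large for one to exist.

The degenerations in Step (1) are due to Manon \cite{Man}, building on Sturmfels--Xu \cite{SX}. The bound on orbits that we use is due to Koll\'ar--Zhuang \cite{KZ}. Invariant rationally connected subvarieties were used to find fixed points by Prokhorov--Shramov \cite{PS}. Abelian groups without fixed points were related to the K-stability of threefolds in \cite{ACKM}.

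Section \ref{general} collects the general results we need, and Section \ref{AG} constructs the varieties $Y_C$. Smooth and nodal curves are treated in Sections \ref{smooth} and \ref{nodal}. Section \ref{further} contains some remarks.

\medskip
\textbf{Notation.} We work over $\C$. A \emph{$\Q$-Fano variety} is a normal projective klt variety with $-K$ ample. A \emph{family} of $\Q$-Fano varieties over a smooth base $B$ is a flat projective morphism $\X\to B$ with $\Q$-Fano fibres and with $K_{\X/B}$ $\Q$-Cartier. Subvarieties are closed and irreducible, and a point counts as rationally connected. As in \cite{OSS}, Gromov--Hausdorff convergence includes convergence of the complex structures.

\section{General results on K-stability and Gromov--Hausdorff limits}\label{general}

For the first three parts of the following theorem and their history see \cite{Xu}. For the last see \cite{LWX,Od}.

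\begin{thm}\label{Kmoduli}
\begin{enumerate}
\item K-semistability is an open condition in families.
\item The K-polystable $\Q$-Fano varieties of given dimension and volume are the closed points of a projective scheme $M^K$. A family of K-semistable $\Q$-Fano varieties over $B$ induces a morphism $B\to M^K$, sending each fibre to its unique K-polystable degeneration.
\item A $\Q$-Fano variety is K-polystable if and only if it admits a (weak) K\"ahler--Einstein metric.
\item On the closure of the locus of smooth varieties in $M^K$, the analytic topology is the Gromov--Hausdorff topology.
\end{enumerate}
\end{thm}

\begin{lem}\label{criterion}
Let a reductive group $G$ act on a $\Q$-Fano variety $Y$. If $Y$ has no $G$-invariant rationally connected subvariety other than itself, then $Y$ is K-polystable.
\end{lem}

\begin{proof}
By \cite{Zhu} and \cite{LX}, K-polystability can be tested on $G$-equivariant special test configurations. We show that all of them are trivial. If $\mathcal Y$ is a nontrivial one, its central fibre $\mathcal Y_0$ induces a nontrivial $G$-invariant valuation on $\C(Y)$. The centre $Z\neq Y$ of this valuation is $G$-invariant, and it is the image of $\mathcal Y_0$ under the rational map $\mathcal Y\dashrightarrow Y$. Since $\mathcal Y_0$ is $\Q$-Fano, it is rationally connected \cite{Zha}. Hence so is $Z$, a contradiction.
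\end{proof}

\begin{thm}[{\cite[Proposition 8]{KZ}}]\label{orbit}
A finite abelian $2$-group acting on a rationally connected projective variety $Z$ has an orbit with at most $2^{\dim Z}$ elements.
\end{thm}

In \cite{KZ} this is stated for smooth $Z$, with an extra factor equal to the $2$-part of $\chi(\O_Z)$. That factor is $1$ for rationally connected $Z$. The singular case follows by passing to an equivariant resolution.

We shall recognize Fano varieties from their Hilbert functions.

\begin{lem}\label{rings}
Let $A=\bigoplus_{m\geq0}A_m$ be a finitely generated graded domain with rational singularities and $A_0=\C$. Suppose that $\dim A_m=h(m)$ for all $m\geq0$, where $h$ is a polynomial of degree $d\geq1$ with $h(-m)=(-1)^dh(m-1)$. Then $X=\Proj A$ is $\Q$-Fano of dimension $d$, and $A$ is its anticanonical ring.

Moreover, let $\mathcal A$ be a finitely generated sheaf of graded algebras on a smooth variety $B$, with locally free graded pieces and with all fibres as above. Then $\Proj\mathcal A\to B$ is a family of $\Q$-Fano varieties.
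\end{lem}

\begin{proof}
The Hilbert series of $A$ satisfies $H(1/t)=(-1)^{d+1}tH(t)$. As $A$ is a Cohen--Macaulay domain, Stanley's theorem \cite{St} shows that $A$ is Gorenstein with canonical module $A(-1)$.

By Demazure's construction, $A=\bigoplus_mH^0(X,\lfloor mD\rfloor)$ for an ample $\Q$-divisor $D$. By asymptotic Riemann--Roch, the coefficient of $m^{d-1}$ in $h(m)$ is a constant minus $\{mD\}\cdot D^{d-1}/(d-1)!$. Since $h$ is a polynomial, this does not depend on $m$, so $D$ is integral. The formula for the canonical module \cite{Wa} now gives $D\sim-K_X$. The cone $\operatorname{Spec}A$ is Gorenstein with rational singularities, hence canonical, and so $X$ is klt \cite[Section 9.3]{Ko}.

In the relative case the dualizing module of $\mathcal A$ over $B$ is invertible. By Nakayama's lemma it is $\mathcal A(-1)$ locally on $B$. Thus the relative anticanonical sheaf of $\Proj\mathcal A$ is $\O(1)$ locally on $B$, and it is $\Q$-Cartier.
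\end{proof}

\section{Algebro-geometric properties of the moduli spaces}\label{AG}

\subsection{Cox rings}\label{cox}

Let $C=(\P^1;p_1,\dots,p_k)$ with $k\geq3$. Let $\mathcal P$ be the stack of rank two bundles $V$ on $\P^1$ with trivialized determinant and with lines $F_i\subset V_{p_i}$. Its Picard group is $\Z\times\Z^k$, with elements
$$L(\ell;\lambda)=\det R\Gamma(V)^{-\ell}\otimes\bigotimes_i(V_{p_i}/F_i)^{\lambda_i}.$$
Put $S(\ell;\lambda)=H^0(\mathcal P,L(\ell;\lambda))$ and $S_C=\bigoplus S(\ell;\lambda)$. An integer in place of $\lambda$ denotes a constant vector. We use the following known facts.

\begin{enumerate}
\item[(a)] $S(\ell;\lambda)$ is the space of $\mathfrak{sl}_2$ conformal blocks of level $\ell$ \cite{Pa,LS}. It vanishes unless $0\leq\lambda_i\leq\ell$ for all $i$. Its dimension is then the multiplicity of $[0]$ in $\prod[\lambda_i]$ for the fusion product
$$[a][b]=[\,|a-b|\,]+[\,|a-b|+2\,]+\dots+[\min(a+b,2\ell-a-b)].$$
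Adding a marked point of weight zero does not change it.

\item[(b)] The domain $S_C$ is generated by elements $s_I$ spanning $S(1;\mathbf 1_I)$, one for each even subset $I\subset\{1,\dots,k\}$. For $k\geq5$ it is the Cox ring of the blow-up $B_C$ of $\P^{k-3}$ at the images of the $p_i$ on a rational normal curve. For a suitable odd subset $J$, the exceptional divisor over $p_i$ is defined by $s_{J\triangle\{i\}}$. See \cite{Ba,Mu,CT,SX}.

\item[(c)] $N_C=\Proj\bigoplus_mS(4m;2m)$ has dimension $k-3$. Its points are the conjugacy classes of tuples $(A_1,\dots,A_k)$ of traceless matrices in $SU(2)$ with $A_1\cdots A_k=1$ \cite{MS}.
\end{enumerate}

\begin{lem}\label{rational}
The ring $S_C$ has rational singularities.
\end{lem}

\begin{proof}
By (a), $S_C$ is a direct summand of the corresponding ring for a line with more marked points. By Boutot's theorem \cite{Bo} we may therefore assume that $k\geq5$ is odd. Then $S_C$ is the Cox ring of the Fano manifold $N_C$, and it has log terminal singularities by \cite{GOST}.
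\end{proof}

\begin{exa}\label{four}
If $k=3$, then $N_C$ is a point. Let $k=4$. Then $N_C=\P^1$, and $S(2;1)=H^0(\P^1,\O(1))$ contains the sections $t_I=s_Is_{I^c}$. On the open substack where $V$ is trivial, $s_\emptyset$ has no zeros and $s_{ij}$ vanishes where $F_i=F_j$. The section $s_{1234}$ vanishes where $(F_i)$ and $(p_i)$ have the same cross-ratio.

Set $F_i=p_i$ for $i=2,3,4$ and use $F_1$ as a coordinate. This identifies $N_C$ with $C$, so that $t_\emptyset$ vanishes at $p_1$ and $t_{1i}$ vanishes at $p_i$. In particular, the zero set of $t_\emptyset t_{ij}$ is either $\{p_i,p_j\}$ or the complementary pair of marked points.
\end{exa}

\subsection{Elementary transformations}\label{elm}

For an even subset $I$, replace $V$ by
$$\ker\Big(V\to\bigoplus_{i\in I}V_{p_i}/F_i\Big)\otimes\O(|I|/2).$$
At $p_i$, for $i\in I$, take as the new line the kernel of the map to $V_{p_i}$. This defines an automorphism $\epsilon_I$ of $\mathcal P$, and $\epsilon_I\epsilon_J\cong\epsilon_{I\triangle J}$; see \cite{AFKM}.

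Pull-back by $\epsilon_I$ multiplies $\det R\Gamma(V)^{-1}$ by $\bigotimes_{i\in I}V_{p_i}/F_i$, and it inverts $V_{p_i}/F_i$ for $i\in I$. So it acts on degrees by
\begin{equation}\label{flip}
\lambda_i\longmapsto\ell-\lambda_i\qquad(i\in I).
\end{equation}
It induces an automorphism of $S_C$, unique up to a character of the grading group. Hence the group of even subsets acts on $N_C$. In terms of (c), $\epsilon_I$ is the tensor product with the rank one local system of monodromy $-1$ at the points of $I$. It replaces $A_i$ by $-A_i$ for $i\in I$.

Let $k\geq5$. The movable cone of $B_C$ is determined by its Cox ring, so it is invariant under \eqref{flip}. Averaging an interior class shows that $(4;2)$ lies in its interior. Hence $N_C$ and $B_C$ are isomorphic in codimension one, and $S_C$ is also the Cox ring of $N_C$.

\subsection{Degenerations over $\Mb_{0,n}$}\label{degenerations}

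Now let $C$ be a stable $n$-pointed curve of genus zero, with $n\geq5$. Its dual tree has $n$ legs and a set $E$ of edges, one for each node. A vertex $v$ corresponds to a line $C_v$ with $k_v\geq3$ special points, indexed by the edges and legs at $v$. We write $S_v$ and $N_v$ for $S_{C_v}$ and $N_{C_v}$.

We regard each edge $e$ as a basis vector of $\Z^E$. For $y\in\Z^E$, extended by zero on the legs, let $y_v\in\Z^{k_v}$ be its restriction to $v$. Define
$$R_{m,y}=\bigotimes_vS_v(4m;2m+2y_v),\qquad R_C=\bigoplus_{m\geq0,\ y\in\Z^E}R_{m,y},\qquad Y_C=\Proj R_C,$$
where $\Proj$ refers to the grading by $m$. The grading by $y$ is an action of the torus $T=(\C^*)^E$. Its quotient is
\begin{equation}\label{Q}
Q_C=\Proj R_C^T=\prod_vN_v,\qquad\dim Q_C=\sum_v(k_v-3)=n-3-|E|.
\end{equation}

The spaces of conformal blocks of level $4m$ and weights $2m$ form vector bundles $\mathcal A_m$ on $\Mb_{0,n}$ \cite{TUY}. We use two results of Manon \cite[Section 1.1]{Man}.
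\begin{itemize}
\item The sum $\mathcal A=\bigoplus\mathcal A_m$ is a sheaf of graded algebras. Its fibre $A_C$ is $R_C$ when $C$ is smooth.
\item For every $C$, the factorization rules give a multiplicative filtration of $A_C$. Its associated graded algebra is the part of $\bigotimes_vS_v$ where the level is $4m$ at each vertex, the weight is $2m$ on each leg, and the two weights at each node agree.
\end{itemize}
The weights at any vertex have even sum. Working inwards from the leaves of the tree, the weights at the nodes are all even. So this associated graded algebra is $R_C$.

\begin{prop}\label{family}
The variety $Y_C$ is $\Q$-Fano of dimension $n-3$, with anticanonical ring $R_C$. The morphism $\Proj\mathcal A\to\Mb_{0,n}$ is a family of $\Q$-Fano varieties. For each $C$ there is a family over $\A^1$ with central fibre $Y_C$ and all other fibres $\Proj A_C$.
\end{prop}

\begin{proof}
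The ring $R_C$ is the invariant ring of a diagonalizable group acting on $\bigotimes S_v$. So it is a finitely generated domain, with rational singularities by Lemma \ref{rational} and \cite{Bo}.

Its Hilbert function is $h(m)=\operatorname{rk}\mathcal A_m$, which does not depend on $C$. We compute it for a chain of $n-2$ lines, each with three special points. By (a), $h(m)$ is the number of lattice points in $mP$, where
\begin{equation}\label{P}
P=\{y\in\mathbb R^{n-3}:\ |y_i|+|y_{i+1}|\leq1\text{ for }1\leq i\leq n-4\}.
\end{equation}
In each orthant these inequalities form a totally unimodular system, so $P$ is a lattice polytope. The interior lattice points of $mP$ are the lattice points of $(m-1)P$. By Ehrhart's theorem and reciprocity, $h$ is a polynomial with $h(-m)=(-1)^{n-3}h(m-1)$. Thus Lemma \ref{rings} applies to $R_C$.

The ring $R_C$ is generated by the monomials in the $s_I$ that generate a monoid depending only on the dual tree. So there is a bound, independent of $C$, on the degrees of generators of $R_C$, and hence of $A_C$. By Nakayama's lemma $\mathcal A$ is finitely generated, and so is the Rees algebra of the filtration of $A_C$.

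The Rees algebra is a flat deformation of $R_C$ to $A_C$. Hence $A_C$ is a domain with rational singularities \cite{El}. Now apply the second part of Lemma \ref{rings} to $\mathcal A$ and to the Rees algebra.
\end{proof}

Let $\Gamma$ consist of the sets of edges and legs that have an even number of elements at every vertex. It is a group under symmetric difference. An element is determined by its legs, which form an arbitrary even subset, so $|\Gamma|=2^{n-1}$.

An element $\gamma\in\Gamma$ gives an even subset $\gamma_v$ at each vertex. The automorphism $\tilde\gamma=\bigotimes_v\epsilon_{\gamma_v}$ preserves $R_C$. By \eqref{flip} it maps $R_{m,y}$ to $R_{m,\gamma y}$, where $\gamma y$ is obtained by changing the sign of $y_e$ for $e\in\gamma$. These automorphisms compose according to the law of $\Gamma$, up to a character of the grading. So together with $T$ they generate a reductive subgroup $G\subset\Aut(Y_C)$, in which $T$ has finite index, and $\Gamma$ acts on $Q_C$.

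Every edge lies on a path between two legs, hence in some element of $\Gamma$. Therefore
\begin{equation}\label{sum}
\sum_{\gamma\in\Gamma}\gamma y=0\qquad\text{for all }y\in\Z^E.
\end{equation}

\section{The case of smooth curves}\label{smooth}

In this section $C$ is a line with $k\geq3$ marked points.

\subsection{Stabilizers}

\begin{lem}\label{stab}
The stabilizer $H$ of a point of $N_C$ in the group of even subsets has order at most $4$. If its order is $4$, then every index $i$ belongs to some $I\in H$.
\end{lem}

\begin{proof}
Traceless elements of $SU(2)$ are unit vectors $a_i\in\mathbb R^3$, and conjugation acts through $SO(3)$. So $I\in H$ if and only if some rotation reverses the $a_i$ with $i\in I$ and fixes the others.

If all the $a_i$ are parallel, then $I$ is empty or the whole set, and $|H|\leq2$. Otherwise the rotation is determined by $I$, and $H$ embeds in $SO(3)$. An elementary abelian $2$-subgroup of $SO(3)$ has order at most $4$, and one of order $4$ fixes no nonzero vector.
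\end{proof}

Thus every orbit in $N_C$ has at least $2^{k-3}=2^{\dim N_C}$ elements. By Theorem \ref{orbit}, no proper invariant subvariety is rationally connected. For $k\geq5$, Lemma \ref{criterion} already shows that $N_C$ is K-polystable.

\subsection{Isomorphisms and deformations}

For $k\geq5$, let $\omega_i\in\Cl(N_C)_\Q$ be the class with $\ell=0$ and $\lambda$ the $i$-th basis vector. The next lemma is essentially known \cite{AC,AFKM}. We prove it in the form needed later.

\begin{lem}\label{smoothTorelli}
Let $k\geq5$, and let $f\colon N_C\to N_{C'}$ be an isomorphism. Then there are a permutation $\sigma$ with $f_*\omega_i=\pm\omega_{\sigma(i)}$ and an isomorphism $C\to C'$ sending $p_i$ to $p'_{\sigma(i)}$. The group $\Aut(N_C)$ is finite.
\end{lem}

\begin{proof}
The prime divisors spanning the extremal rays of the effective cone are those defined by the $s_I$. Their classes $(1;\mathbf 1_I)$ are the vertices of a $k$-dimensional demicube. For $k\geq5$, the affine symmetries of this polytope form the Weyl group $W(D_k)$. So $f_*$ is a permutation $\sigma$ of the coordinates followed by a transformation \eqref{flip}. This gives the first assertion.

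The group of even subsets acts transitively on the odd subsets. After composing $f$ with an elementary transformation, we may therefore assume that $B_C\dashrightarrow B_{C'}$ sends the exceptional divisor over $p_i$ to the one over $p'_{\sigma(i)}$. It preserves the canonical class, hence also the hyperplane class. So it is induced by a projective transformation sending $p_i$ to $p'_{\sigma(i)}$. This transformation matches the unique rational normal curves through the two sets of points.

If $C=C'$ and $f_*$ is the identity, the projective transformation fixes $k$ points in general position, so $f$ is the identity. Hence $\Aut(N_C)$ embeds in $W(D_k)$.
\end{proof}

\begin{lem}\label{def}
If $k=2r+3\geq5$, then $h^1(N_C,T_{N_C})\leq k-3$.
\end{lem}

\begin{proof}
Counting moduli of the blown-up points gives $h^1(B_C,T_{B_C})=k-3$. If $r=1$, then $N_C=B_C$. If $r\geq2$, then $N_C$ is obtained from $B_C$ by flipping subvarieties of dimension at most $r-1$; see \cite{Mu} and \cite[Section 4]{AC}. So the two manifolds share an open set $U$ whose complement has codimension at least $3$ in $B_C$ and at least $2$ in $N_C$. By local cohomology,
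$$H^1(N_C,T_{N_C})\hookrightarrow H^1(U,T_U)\cong H^1(B_C,T_{B_C}).\qedhere$$
\end{proof}

\section{The case of nodal curves}\label{nodal}

We return to an arbitrary stable curve $C$ and the notation of Section \ref{degenerations}.

\subsection{K-polystability}

\begin{lem}\label{bigorbits}
Every $\Gamma$-orbit in $Q_C$ has at least $2^{\dim Q_C}$ elements.
\end{lem}

\begin{proof}
Let $q=(q_v)\in Q_C$, and let $H_v$ be the stabilizer of $q_v$. Then $\gamma$ fixes $q$ if and only if $\gamma_v\in H_v$ for all $v$. Choose a root of the tree and construct such a $\gamma$ outwards from it.

At the root there are at most $4$ choices. At any other vertex $v$, it has already been decided whether $\gamma_v$ contains the edge leading towards the root. By Lemma \ref{stab} this leaves at most $2$ choices. There are $|E|$ such vertices, so the stabilizer of $q$ has order at most $2^{|E|+2}$. The orbit has at least $2^{n-3-|E|}$ elements, and we conclude by \eqref{Q}.
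\end{proof}

\begin{prop}\label{polystable}
The variety $Y_C$ is K-polystable.
\end{prop}

\begin{proof}
Let $Z\subset Y_C$ be a $G$-invariant rationally connected subvariety, with prime ideal $\mathfrak p\subset R_C$. This ideal is homogeneous for the grading by $(m,y)$. For $f\in R_{m,y}$ put
$$\nu(f)=\prod_{\gamma\in\Gamma}\tilde\gamma(f).$$
By \eqref{sum}, $\nu(f)\in R_C^T$. As $\mathfrak p$ is prime and invariant, $\nu(f)\in\mathfrak p$ if and only if $f\in\mathfrak p$.

Taking $f\notin\mathfrak p$ with $m>0$, we see that $\mathfrak p\cap R_C^T$ defines a nonempty subvariety $Z_0\subset Q_C$. It is $\Gamma$-invariant. It is dominated by $Z$, hence rationally connected. By Theorem \ref{orbit} it contains an orbit with at most $2^{\dim Z_0}$ elements. Lemma \ref{bigorbits} forces $Z_0=Q_C$, that is, $\mathfrak p\cap R_C^T=0$.

So $\nu(f)=0$ for every homogeneous $f\in\mathfrak p$. Since $R_C$ is a domain, $\mathfrak p=0$ and $Z=Y_C$. Now apply Lemma \ref{criterion}.
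\end{proof}

\subsection{The maximal torus}

Put $\Sigma=\{y:R_{1,y}\neq0\}$. At level $4$, the weights $0,2,4$ multiply like the trivial, standard and sign representations of $\mathfrak S_3$. Hence $y\in\Sigma$ if and only if $y\in\{0,\pm1\}^E$ and, at every vertex $v$,
\begin{equation}\label{Sigma}
\begin{gathered}
\text{either $y_v$ has at least two zero entries,}\\
\text{or it has no zero entry and an even number of entries $+1$.}
\end{gathered}
\end{equation}
In particular $0$ and all $\pm e$ lie in $\Sigma$, so $T$ acts faithfully on $Y_C$.

Suppose that $\pm y\in\Sigma$. The common zero locus in $Q_C$ of $R_{1,y}\cdot R_{1,-y}\subset R_{2,0}$ is the union of the preimages of proper closed subsets $Z_v(y)\subset N_v$. If $k_v=4$, then $Z_v(y)$ is the set of points of $N_v$ whose whole preimage lies in this zero locus.

\begin{lem}\label{zeros}
Let $k_v=4$, and identify $N_v$ with $C_v$ as in Example \ref{four}.
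\begin{enumerate}
\item If $e$ is an edge at $v$, then $Z_v(e)$ consists of the four special points. For any other edge it is empty.
\item If $e\neq f$ are edges at $v$, then $Z_v(e+f)$ and $Z_v(e-f)$ are, in some order, the pair $\{p_e,p_f\}$ and its complement.
\end{enumerate}
\end{lem}

\begin{proof}
If $y_v=0$, then $S_v(4;2)=H^0(\P^1,\O(2))$ has no base points. Otherwise, label the special points $1,\dots,4$ with $e=1$ and $f=2$. By (b), each of the spaces $S_v(4;2\pm2y_v)$ is spanned by a single monomial in the $s_I$. The two monomials are:
\begin{itemize}
\item $s_{12}s_{13}s_{14}s_{1234}$ and $s_{34}s_{24}s_{23}s_\emptyset$, for $y=e$;
\item $s_{12}^2s_{1234}^2$ and $s_{34}^2s_\emptyset^2$, for $y=e+f$;
\item $s_{13}^2s_{14}^2$ and $s_{24}^2s_{23}^2$, for $y=e-f$.
\end{itemize}
Their products are $t_\emptyset t_{12}t_{13}t_{14}$, $(t_\emptyset t_{12})^2$ and $(t_{13}t_{14})^2$. The lemma follows from Example \ref{four}.
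\end{proof}

\begin{lem}\label{product}
Every isomorphism $Q_C\to Q_{C'}$ is a product of isomorphisms $N_v\to N_{\pi(v)}$, for a bijection $\pi$ between the vertices of valence at least $4$.
\end{lem}

\begin{proof}
The $N_v$ are rational, so $\Cl(Q_C)=\bigoplus\Cl(N_v)$. The effective cone is the direct sum of the effective cones of the factors. For $k_v=4$ the summand is a ray. For $k_v\geq5$ it is indecomposable, because the relations
$$[s_I]+[s_{I\triangle\{a,b,c,d\}}]=[s_{I\triangle\{a,b\}}]+[s_{I\triangle\{c,d\}}]$$
connect all of its extremal rays. So an isomorphism permutes the summands. The projection to $N_v$ contracts exactly the curves on which all nef Cartier classes in the corresponding summand vanish. Hence the isomorphism also permutes the projections.
\end{proof}

\begin{prop}\label{torus}
The torus $T$ is a maximal torus of $\Aut(Y_C)$.
\end{prop}

\begin{proof}
Let $T_1\supset T$ be a torus in $\Aut(Y_C)$. It acts on the anticanonical ring $R_C$ and preserves each $R_{m,y}$. So it acts on $Q_C$, and by Lemma \ref{product} on each factor.

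If $k_v\geq5$, the action on $N_v$ is trivial by Lemma \ref{smoothTorelli}. If $k_v=4$, there is an edge $e$ at $v$, because $n\geq5$. Then $T_1$ preserves the four points $Z_v(e)$, so again it acts trivially. Thus the general $T_1$-orbit lies in a fibre of $Y_C\dashrightarrow Q_C$, which has dimension $|E|$. A torus acting faithfully has a free general orbit, so $\dim T_1\leq|E|$ and $T_1=T$.
\end{proof}

\subsection{Recovering the curve}

\begin{prop}\label{Torelli}
If $Y_C\cong Y_{C'}$, then $C\cong C'$ up to relabelling the marked points.
\end{prop}

\begin{proof}
Primes will denote the objects attached to $C'$.

\emph{Step 1: the gradings.} By Proposition \ref{torus} and the conjugacy of maximal tori, we may assume that the isomorphism carries $T$ to $T'$. It induces an isomorphism of anticanonical rings sending $R_{m,y}$ to $R'_{m,\tau(y)+m\chi}$, for a lattice isomorphism $\tau\colon\Z^E\to\Z^{E'}$ and some $\chi\in\Z^{E'}$. By \eqref{sum}, the elements of $\Sigma$ sum to zero, and so do those of $\Sigma'$. Hence $\chi=0$. In particular we obtain an isomorphism $Q_C\to Q_{C'}$, and a bijection $\pi$ as in Lemma \ref{product}.

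\emph{Step 2: the edges.} Put $\Sigma_0=\Sigma\cap(-\Sigma)$. Call a nonzero $y\in\Sigma_0$ \emph{decomposable} if $y=a+b$ with $a,b\in\Sigma_0\setminus\{0\}$ and $a-b\in\Sigma_0$. We claim that the indecomposable elements are exactly the vectors $\pm e$.

In a decomposition, all entries of $a$, $b$, $a+b$ and $a-b$ lie in $\{0,\pm1\}$. So $a$ and $b$ have disjoint supports, and $\pm e$ is indecomposable.

Conversely, suppose that $y\in\Sigma_0$ is nonzero on at least two edges. There is a vertex $v$ such that the support of $y$ meets at least two branches of the tree at $v$. Divide the branches into two groups, each meeting the support, and write $y=a+b$ accordingly. At a vertex $w\neq v$, each of $a$, $b$, $a-b$ restricts to $0$ or $\pm y_w$. So these vectors and their negatives satisfy \eqref{Sigma} at $w$. The same holds at $v$ if $y_v$ has two zero entries.

It remains to treat the case where $y_v$ has no zero entry. Since both $y$ and $-y$ satisfy \eqref{Sigma}, $k_v$ is even and at least $4$. Take one of the groups to consist of two branches. Then $a_v$ and $b_v$ each have at least two zeros, and $\pm(a-b)_v$ differ from $y_v$ by an even number of signs. So $y$ is decomposable, which proves the claim.

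It follows that $\tau(e)=\pm e'$ for a bijection $e\mapsto e'$ from $E$ to $E'$.

\emph{Step 3: the tree.} First let $k_v\geq5$. The $R_C^T$-module $\bigoplus_mR_{m,e}$ defines a rank one sheaf on $Q_C$. The component of its class in $\Cl(N_v)$ is $2\omega_e$ if $e$ is at $v$, and zero otherwise. These classes are preserved, up to sign, by our isomorphism. So $e$ is at $v$ if and only if $e'$ is at $\pi(v)$. In that case $N_v\to N_{\pi(v)}$ sends $\omega_e$ to $\pm\omega_{e'}$.

For $k_v=4$, Lemma \ref{zeros}(1) likewise shows that $e$ is at $v$ if and only if $e'$ is at $\pi(v)$.

By \eqref{Sigma}, two distinct edges $e,f$ meet at a trivalent vertex if and only if $\pm e\pm f\notin\Sigma$, for any choice of signs. Pairwise adjacent edges of a tree have a common vertex. Hence $e\mapsto e'$ also matches the trivalent vertices that carry at least two edges. The endpoints of edges not yet accounted for are the trivalent vertices with one edge and two legs. So $\pi$ extends to an isomorphism of dual trees, compatible with $e\mapsto e'$ and preserving valences.

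\emph{Step 4: the components.} For each $v$ we need an isomorphism $C_v\to C'_{\pi(v)}$ that preserves the special points and sends $p_e$ to $p_{e'}$ for every edge $e$ at $v$. For $k_v=3$ this is clear. For $k_v\geq5$ it follows from Step 3 and Lemma \ref{smoothTorelli}.

Let $k_v=4$. By Lemma \ref{zeros}, the map $N_v\to N_{\pi(v)}$ gives an isomorphism $C_v\to C'_{\pi(v)}$ that preserves the special points. For edges $e\neq f$ at $v$, it sends $\{p_e,p_f\}$ to $\{p_{e'},p_{f'}\}$ or to the complementary pair. The Klein four-group acts on any four-pointed line. It is transitive on the points and preserves each partition into pairs. Composing with one of its elements, we can send $p_e$ to $p_{e'}$ for one edge $e$. Then $p_f$ goes to $p_{f'}$ for every other edge $f$ at $v$.

These isomorphisms glue to an isomorphism $C\to C'$ that preserves the set of marked points.
\end{proof}

\subsection{Proof of Theorem \ref{MT}}

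Part (1) follows from Propositions \ref{polystable} and \ref{torus} and Theorem \ref{Kmoduli}(3). For the last assertion, a K-polystable variety with finite automorphism group is K-stable, so Lemma \ref{smoothTorelli} applies.

By Proposition \ref{family}, each fibre $\Proj A_C$ degenerates to $Y_C$. By Theorem \ref{Kmoduli}(1) it is K-semistable, and $Y_C$ is its K-polystable degeneration. Theorem \ref{Kmoduli}(2) then gives a morphism $\Mb_{0,n}\to M^K$ sending $C$ to $Y_C$. The variety $Y_C$ does not depend on the order of the marked points, so this morphism factors through $\Mb_{0,n}/\mathfrak S_n$. The resulting morphism $\Phi$ is injective by Proposition \ref{Torelli}. This proves (2).

The image of $\Phi$ is closed and irreducible of dimension $n-3$, and the points $[N_C]$ are dense in it. Let $n$ be odd. By Lemma \ref{def}, $M^K$ has dimension at most $n-3$ at $[N_C]$. Hence the image is an irreducible component. A finite bijective morphism from a normal variety onto this component is its normalization.

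By Theorem \ref{Kmoduli}(4), the component with its analytic topology is $M_n^{GH}$. So $\Phi$ is a continuous bijection from a compact space onto the Hausdorff space $M_n^{GH}$, and is therefore a homeomorphism. This proves (3). \qed

\section{Further discussion}\label{further}

\subsection{Some remarks}

The points of $\Mb_{0,n}$ with trivalent dual tree give the toric limits. For the chain, the limit is the toric Fano variety of the polytope \eqref{P}. When $n=5$ this is the quartic surface with four nodes, $(\P^1\times\P^1)/(\Z/2\Z)$, denoted $X_4^T$ in \cite{OSS}. The curves with one node give the K-polystable quartic surfaces with two nodes.

For odd $n$, a smooth $n$-pointed line determines both an intersection of two quadrics in $\P^{n-1}$ and its variety of linear spaces $N_C$. By \cite{SS}, the K\"ahler--Einstein metrics on the first are compactified by the GIT quotient of binary forms of degree $n$. That quotient forgets the relative position of colliding points. Theorem \ref{MT} shows that the metrics on $N_C$ remember it at every scale.

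\subsection{On curves of positive genus}

For a curve of genus $g$ with $n\geq1$ marked points, twisting by local systems of order two gives a group of order $2^{2g+n-1}$. The moduli space has dimension $3g-3+n$, so the count in Section \ref{smooth} falls short by $g$. There is a second difficulty at the boundary. A separating node with no marked point on one side lies on no path between legs, so \eqref{sum} fails for it.

\begin{quest}
Let $g\geq1$ and let $n$ be odd. Which birational model of $\Mb_{g,n}/\mathfrak S_n$ parametrizes the K-polystable limits of the Fano moduli spaces of rank two parabolic bundles?
\end{quest}

\begin{thebibliography}{AFKM}
\bibitem[ACKM]{ACKM} H. Abban, I. Cheltsov, T. Kishimoto, F. Mangolte, \emph{K-stability of Fano 3-folds in the World of Null-A}, arXiv:2505.04330.
\bibitem[AC]{AC} C. Araujo, C. Casagrande, \emph{On the Fano variety of linear spaces contained in two odd-dimensional quadrics}, Geom. Topol. 21 (2017).
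\bibitem[AFKM]{AFKM} C. Araujo, T. Fassarella, I. Kaur, A. Massarenti, \emph{On automorphisms of moduli spaces of parabolic vector bundles}, arXiv:1902.04136.
\bibitem[Ba]{Ba} S. Bauer, \emph{Parabolic bundles, elliptic surfaces and $SU(2)$-representation spaces of genus zero Fuchsian groups}, Math. Ann. 290 (1991).
\bibitem[Bo]{Bo} J.-F. Boutot, \emph{Singularit\'es rationnelles et quotients par les groupes r\'eductifs}, Invent. Math. 88 (1987).
\bibitem[Cas]{Cas} C. Casagrande, \emph{Rank 2 quasiparabolic vector bundles on $\P^1$ and the variety of linear subspaces contained in two odd-dimensional quadrics}, Math. Z. 280 (2015).
\bibitem[CT]{CT} A.-M. Castravet, J. Tevelev, \emph{Hilbert's 14th problem and Cox rings}, Compos. Math. 142 (2006).
\bibitem[El]{El} R. Elkik, \emph{Singularit\'es rationnelles et d\'eformations}, Invent. Math. 47 (1978).
\bibitem[GOST]{GOST} Y. Gongyo, S. Okawa, A. Sannai, S. Takagi, \emph{Characterization of varieties of Fano type via singularities of Cox rings}, J. Algebraic Geom. 24 (2015).
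\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.
\bibitem[KZ]{KZ} J. Koll\'ar, Z. Zhuang, \emph{Essential dimension of isogenies}, arXiv:2402.15362.
\bibitem[LS]{LS} Y. Laszlo, C. Sorger, \emph{The line bundles on the moduli of parabolic $G$-bundles over curves and their sections}, Ann. Sci. \'Ec. Norm. Sup\'er. 30 (1997).
\bibitem[LWX]{LWX} C. Li, X. Wang, C. Xu, \emph{On the proper moduli spaces of smoothable K\"ahler--Einstein Fano varieties}, Duke Math. J. 168 (2019).
\bibitem[LX]{LX} C. Li, C. Xu, \emph{Special test configuration and K-stability of Fano varieties}, Ann. of Math. 179 (2014).
\bibitem[LiuX]{LiuXu} Y. Liu, C. Xu, \emph{K-stability of cubic threefolds}, Duke Math. J. 168 (2019).
\bibitem[MM]{MM} T. Mabuchi, S. Mukai, \emph{Stability and Einstein--K\"ahler metric of a quartic del Pezzo surface}, in Einstein metrics and Yang--Mills connections, Dekker, 1993.
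\bibitem[Man]{Man} C. Manon, \emph{The algebra of conformal blocks}, J. Eur. Math. Soc. 20 (2018); arXiv:0910.0577.
\bibitem[MS]{MS} V. B. Mehta, C. S. Seshadri, \emph{Moduli of vector bundles on curves with parabolic structures}, Math. Ann. 248 (1980).
\bibitem[Mu]{Mu} S. Mukai, \emph{Finite generation of the Nagata invariant rings in A-D-E cases}, RIMS preprint 1502 (2005).
\bibitem[Od]{Od} Y. Odaka, \emph{Compact moduli spaces of K\"ahler--Einstein Fano varieties}, Publ. Res. Inst. Math. Sci. 51 (2015).
\bibitem[OSS]{OSS} Y. Odaka, C. Spotti, S. Sun, \emph{Compact moduli spaces of Del Pezzo surfaces and K\"ahler--Einstein metrics}, J. Differential Geom. 102 (2016).
\bibitem[Pa]{Pa} C. Pauly, \emph{Espaces de modules de fibr\'es paraboliques et blocs conformes}, Duke Math. J. 84 (1996).
\bibitem[PS]{PS} Yu. Prokhorov, C. Shramov, \emph{Jordan property for Cremona groups}, Amer. J. Math. 138 (2016).
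\bibitem[SS]{SS} C. Spotti, S. Sun, \emph{Explicit Gromov--Hausdorff compactifications of moduli spaces of K\"ahler--Einstein Fano manifolds}, arXiv:1705.00377.
\bibitem[St]{St} R. Stanley, \emph{Hilbert functions of graded algebras}, Adv. Math. 28 (1978).
\bibitem[SX]{SX} B. Sturmfels, Z. Xu, \emph{Sagbi bases of Cox--Nagata rings}, J. Eur. Math. Soc. 12 (2010).
\bibitem[TUY]{TUY} A. Tsuchiya, K. Ueno, Y. Yamada, \emph{Conformal field theory on universal family of stable curves with gauge symmetries}, Adv. Stud. Pure Math. 19 (1989).
\bibitem[Wa]{Wa} K. Watanabe, \emph{Some remarks concerning Demazure's construction of normal graded rings}, Nagoya Math. J. 83 (1981).
\bibitem[Xu]{Xu} C. Xu, \emph{K-stability of Fano varieties}, Cambridge Univ. Press, 2025.
\bibitem[XZ]{XZ} C. Xu, Z. Zhuang, \emph{Open problems in K-stability of Fano varieties}, arXiv:2601.15576.
\bibitem[Zha]{Zha} Q. Zhang, \emph{Rational connectedness of log $\Q$-Fano varieties}, J. Reine Angew. Math. 590 (2006).
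\bibitem[Zhu]{Zhu} Z. Zhuang, \emph{Equivariant K-stability and optimal destabilization}, Invent. Math. 226 (2021).
\end{thebibliography}

\end{document}
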